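\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\cA}{\mathcal A}
\newcommand{\cT}{\mathcal T}
\newcommand{\cL}{\mathcal L}
\newcommand{\cC}{\mathcal C}
\newcommand{\La}{\Lambda}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}

\title[Quantization of blow-up rates]{Quantization of blow-up rates for analytic energy-critical corotational wave maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider finite time blow-up for $1$-corotational wave maps from $\R^{1+2}$ to $\mathbb S^2$, with no restriction on the energy. Smooth data are known to produce the stable rate of Rapha\"el and Rodnianski and the quantized rates of Jeong. We prove that for real analytic data this list is complete. It suffices that the data be smooth, and analytic near the circle where the backward light cone of the singularity meets the initial plane. The main point is a unique continuation property at the singularity: the scale cannot vanish to infinite order, although $C^\infty$ wave maps can concentrate at scale $e^{-1/(T-t)}$. To prove it, we identify the Taylor coefficients of the incoming radiation with moments of the scale and use the positivity of these moments.
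\end{abstract}

\maketitle

\section{Introduction}

\subsection{Wave map problem}
A wave map $\Phi:\R^{1+2}\to\mathbb S^2$ is a solution of
\[
\partial_{tt}\Phi-\Delta\Phi=(|\nabla\Phi|^2-|\partial_t\Phi|^2)\Phi .
\]
Rescaling does not change the conserved energy $\frac12\int|\nabla_{t,x}\Phi|^2$. The energy therefore neither prevents a solution from shrinking to a point nor selects the speed at which it shrinks. This paper determines the possible speeds for analytic corotational solutions.

\subsection{Corotational symmetry and the harmonic map}
For $\Phi=(\sin u\cos\theta,\sin u\sin\theta,\cos u)$ with $u=u(t,r)$, the equation becomes
\begin{equation}\label{wm}
\partial_{tt}u-\partial_{rr}u-\frac1r\partial_ru+\frac{\sin 2u}{2r^2}=0,\qquad (u,\partial_tu)|_{t=0}=(u_0,\dot u_0).
\end{equation}
We call the data smooth if the corresponding data for $\Phi$ are smooth. The solution is then smooth, up to $r=0$, throughout its lifespan. Up to scaling and the symmetries $u\mapsto\pm u+n\pi$, the only nonconstant static solution of finite energy is $Q(r)=2\arctan r$.

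Numerical work \cite{BCT} indicated that singularities form by concentration of $Q$, and Struwe \cite{Str} proved this along a sequence of times. After the sequential decomposition of C\^ote \cite{Cote}, the following description was obtained. We write $\|(v,\dot v)\|_{\mathcal H}^2=\int(v_r^2+r^{-2}v^2+\dot v^2)\,r\,dr$.

\begin{theorem}[Soliton resolution \cite{DKMM,JL}]\label{thm:sr}
Let $u$ be a finite energy solution of \eqref{wm} with maximal time $T<\infty$. There are $J\ge1$, signs $\iota_j$, continuous scales $\lambda_1(t)\ll\dots\ll\lambda_J(t)\ll T-t$ and a pair $(u^*,\dot u^*)$ of finite energy such that
\[
\Big\|\Big(u(t)-u^*-\sum_{j=1}^J\iota_jQ\big(\cdot/\lambda_j(t)\big),\ \partial_tu(t)-\dot u^*\Big)\Big\|_{\mathcal H}\to0\qquad\text{as }t\to T.
\]
\end{theorem}

\subsection{Blow-up near $Q$}
Theorem \ref{thm:sr} leaves the scales undetermined, and in the energy class they are not rigid. Krieger, Schlag and Tataru \cite{KST} obtained a continuum of rates from data with limited regularity across the backward light cone. Jendrej, Lawrie and Rodriguez \cite{JLR} determined the rate of a one-bubble solution for a class of prescribed profiles $(u^*,\dot u^*)$. For higher equivariance classes, see \cite{JYZ,KP,RR,RSt}.

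For smooth data, Rapha\"el and Rodnianski \cite{RR} constructed a stable regime, also studied formally in \cite{OS}. With the constant found by Kim \cite{Kim}, its rate is
\begin{equation}\label{stable}
\lambda(t)=(2e^{-1}+o(1))\,(T-t)\,e^{-\sqrt{|\log(T-t)|}}.
\end{equation}
Jeong \cite{Jeong}, building on the work of Rapha\"el and Schweyer \cite{RSch} on the heat flow, constructed for every integer $\ell\ge2$ smooth solutions with the quantized rate
\begin{equation}\label{quant}
\lambda(t)=(c+o(1))\frac{(T-t)^\ell}{|\log(T-t)|^{\ell/(\ell-1)}},\qquad c>0;
\end{equation}
see also \cite{LYZ}.

These are existence results. Quantization in the full sense means that no other rate occurs. For the supercritical heat equation, such statements are proved with the maximum principle \cite{Miz}. For dispersive equations the problem is raised, for instance, in \cite{KimCSS}, and recent work shows that smoothness is not the right hypothesis. Colbrook \cite{Col}, who imposes no symmetry, constructed $C^\infty$ wave maps into the sphere and many other targets that concentrate at the \emph{flat} scale $e^{-1/(T-t)}$. See \cite{Kad} for a failure of quantization for the critical wave equation.

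\subsection{Main theorem}
We show that quantization holds in the analytic class.

\begin{theorem}[Quantization for analytic data]\label{thm:main}
Let $(u_0,\dot u_0)$ be smooth data of finite energy for which the solution of \eqref{wm} blows up at time $T<\infty$. Assume that $u_0$ and $\dot u_0$ are real analytic in a neighborhood of $r=T$. Then $J=1$ in Theorem \ref{thm:sr}, and $\lambda=\lambda_1$ satisfies either \eqref{stable}, or \eqref{quant} for some integer $\ell\ge2$. In particular $\lambda(t)\ge(T-t)^N$ for some $N$ and all $t$ close to $T$.
\end{theorem}

\begin{remark}[Unique continuation]
There is no assumption on the energy, the degree, the radiation or the size of $\lambda$. The central step is Proposition \ref{prop:noflat}, which says that $\lambda$ cannot vanish to infinite order. Equivalently, a flat corotational singularity must come from a failure of analyticity of the data on the circle $r=T$.
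\end{remark}

\begin{remark}[All the rates occur]
The data in \cite{RR} form an open set, which contains analytic data. In \cite{Jeong} one may take the initial remainder to be zero and the cutoff to be supported in $[0,3/2]$. In the notation of that paper the data are then analytic for $3B_0/2<r<B_1$, while $T=(\ell+o(1))B_0\ll B_1$. So the list in Theorem \ref{thm:main} cannot be shortened.
\end{remark}

\begin{remark}[Results used]
Apart from the local theory, the only result on wave maps that we use is Theorem \ref{thm:sr}. In particular, the constant in \eqref{stable} and the exponents in \eqref{quant} are derived here independently of \cite{Jeong,Kim,RR}.
\end{remark}

\subsection{Notation}
We work in the variables
\[
q=T-t+r,\qquad x=2r,\qquad p=q-x=T-t-r,
\]
and regard $u$ as a function of $(q,x)$ on $\cC=\{0<x\le q\le T\}$. A \emph{slice} $q=\mathrm{const}$ is an outgoing light cone. The singularity is at $q=0$, so the past is the direction of \emph{increasing} $q$. The operator $D=\partial_q+\partial_x$ differentiates along the incoming rays $p=\mathrm{const}$. We put
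\[
|\varphi|_1=|\varphi|+|x\partial_x\varphi|,\qquad \omega(\xi)=\min(1,\xi)^{3/4}.
\]
We write $X\asymp Y$ for $X\lesssim Y\lesssim X$. The symbol $o(1)$ refers to the limit $q\to0$. For an interval $I$, its \emph{top} is its right endpoint, and $I'$ is the concentric interval of half the length.

\subsection{Strategy of the proof}
On outgoing cones the solution is uniformly smooth with respect to $x\partial_x$, however rough the emitted waves are. An Abel transform $\cA$ turns the linear equation into transport along incoming rays. The function $A=\cA u$ plays the role of the incoming radiation. If $\La(q)\approx2\lambda(T-q)$ is the scale on the slice $q$, then $A$ and $\La$ are coupled in two ways.

First, the radiation drives the bubble. To leading order, $\La''\log(q/\La)\approx A$. We cannot assume at the outset that $\La$ varies regularly, so we prove a gradient bound which persists when $\La$ nearly vanishes. It follows that a nonzero incoming wave forces a lower bound on $\La$. An outer bubble would act as such a wave, and this gives $J=1$.

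Second, the bubble is a source for the radiation. If $A=\sum\alpha_n(q)p^n$, then
\[
\alpha_n'\approx(n+1)(n+2)\La q^{-n-3}.
\]
If $\La$ is flat, the first relation forces $\alpha_n(0+)=0$ for all $n$. Hence
\[
\alpha_n(q_1)\approx(n+1)(n+2)\int_0^{q_1}\La q^{-n-3}\,dq .
\]
Analyticity bounds the left side by $C^n$. Since $\La>0$, the right side grows faster than any exponential. This is the mechanism of the Pringsheim--Landau theorem on singularities of transforms of positive measures. To make it survive the nonlinear errors as $n\to\infty$, we iterate with losses that are only polynomial in the order. Vanishing of order $N$ below $q_1$ implies vanishing of order $9N/8$ below $N^{-C/N}q_1$. These thresholds have a positive limit, below which $\La$ would be zero.

Once the order of vanishing is finite, the two relations force it to be an integer and determine the logarithmic corrections.

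Several tools are borrowed. Outgoing null coordinates are used as in Christodoulou \cite{Chr}, and the first order variables come from the Bogomol'nyi structure exploited in \cite{RR,RSt}. We use Simon's proof of H\"older estimates by rescaling \cite{Sim}, a point selection argument as in \cite{PQS}, and envelopes as in \cite{Tao}. Nonlocal laws similar to \eqref{law} below appear for the heat flow in \cite{BHK,DPW} and for global wave maps in \cite{Pil}.

\subsection*{Organization of the paper}
Section 2 sets up the flow on outgoing cones. Section 3 derives the modulation equation and shows that $J=1$. These two sections use only smoothness. Section 4 excludes flat blow-up, and Section 5 computes the rates. A linear Liouville theorem is proved in the appendix.

\section{The flow on outgoing light cones}

\subsection{The equation}
In the variables $(q,x)$, equation \eqref{wm} reads
\begin{equation}\label{eq}
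\cL u=-g(u),\qquad \cL=\big(x^2\partial_x+\tfrac x2\big)\partial_q+(x\partial_x)^2-1,\qquad g(u)=u-\sin u\cos u .
\end{equation}
Equivalently, $\psi=x^{1/2}u$ satisfies
\begin{equation}\label{psi}
D\psi_x=x^{-3/2}\big(\tfrac34u-g(u)\big).
\end{equation}
The energy bounds $u$ uniformly. Differentiate \eqref{psi} $j-1$ times in $x$ and integrate along incoming rays from the slice $q=T$. By induction $|\partial_x^j\psi|\lesssim x^{1/2-j}$, that is,
\begin{equation}\label{conormal}
|(x\partial_x)^ju|\le C_j\quad\text{on }\cC,\qquad j\ge0.
\end{equation}

Set $y=xu_x+\sin u$ and $z=y+xu_q$. A direct computation from \eqref{eq} gives
\begin{gather}
2x\,Dy=y+(2\cos u-1)z,\qquad 2x\,\partial_xz=z+(2\cos u-1)y,\label{dirac}\\
\partial_q\Big(\frac{1+\cos u}{2}\,\frac yx\Big)+\partial_x\Big(\frac{1+\cos u}{2}\,\frac{y+z}x\Big)=-\frac{yz\sin u}{x^2}.\label{mom}
\end{gather}
Since $y,z=O(x)$ at the axis,
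\begin{equation}\label{z}
z(x)=\frac{x^{1/2}}2\int_0^x(2\cos u-1)\,y\,x'^{-3/2}\,dx'.
\end{equation}

\subsection{The linear dynamics}
On each slice define
\begin{align*}
\cT\varphi(x)&=x^{1/2}\partial_x\int_0^x\frac{\varphi(x')\,dx'}{(x-x')^{1/2}}=\int_0^1\big(\tfrac12\varphi+x\varphi_x\big)(ax)\,\frac{da}{(1-a)^{1/2}},\\
\cA\varphi&=x^{-1}\cT\partial_x(x\varphi).
\end{align*}
By \eqref{conormal}, $x|\cA u|\lesssim1$ on $\cC$.

\begin{lemma}[Reduction to transport]\label{lem:lin}
Let $\varphi$ be smooth up to $x=0$ and $\cL\varphi=-\sigma$. Then
\begin{equation}\label{inv}
\partial_x(x\varphi)=\frac1\pi\int_0^x\frac{x'^{1/2}\cA\varphi\,dx'}{(x-x')^{1/2}},\qquad
x\varphi=\frac2\pi\int_0^x(x-x')^{1/2}x'^{1/2}\cA\varphi\,dx',
\end{equation}
and consequently
\begin{equation}\label{invb}
|\varphi|_1(x)\lesssim\int_0^1|x\cA\varphi|(ax)\,\frac{da}{\sqrt{a(1-a)}}.
\end{equation}
Moreover $D\cA\varphi=-x^{-2}\cT\sigma$, so that for a step $d>0$
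\begin{equation}\label{duh}
\cA\varphi(q,x)=\cA\varphi(q+d,x+d)+\int_0^d\frac{\cT\sigma(q+s,x+s)}{(x+s)^2}\,ds.
\end{equation}
If $|\sigma|_1(q+s,x')\le\Sigma(s+x')$ for $0\le s\le d$ and $x'\le x+s$, with $\Sigma$ nondecreasing, then
\begin{equation}\label{green}
\big(|\varphi|_1+x|\cA\varphi|\big)(q,x)\lesssim x\sup_{d\le x'\le d+x}|\cA\varphi(q+d,x')|+\int_1^\infty\Sigma(ax)\frac{da}{a^2}.
\end{equation}
\end{lemma}

\begin{proof}
Formula \eqref{inv} is Abel's inversion formula. We have $\cT x^n=t_nx^n$ with $(n+\frac12)t_{n+1}=(n+1)t_n$. Hence for $\varphi=c(q)x^n$, both $D\cA\varphi$ and $x^{-2}\cT\cL\varphi$ equal
\[
(n+1)t_n\big(c'x^{n-1}+(n-1)cx^{n-2}\big).
\]
The general case follows by polynomial approximation. Finally $|\cT\sigma|(q+s,x+s)\lesssim\Sigma(x+2s)$, which bounds $x|\cA\varphi|$. The right side of \eqref{green} is nondecreasing in $x$, so \eqref{invb} gives the bound for $|\varphi|_1$.
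\end{proof}

\subsection{Decomposition of the flow}
Let $U_\La(x)=2\arctan(\La/x)=\pi-Q(x/\La)$. By Theorem \ref{thm:sr}, the kinetic energy in $r\le T-t$ tends to zero. The energy also makes $u$ uniformly H\"older continuous in $\log r$. Together these give $u(t,r)-u(t',r)=o(1)$ whenever both points lie in the cone and $|t-t'|\lesssim r$. In particular, $\lambda_j$ changes by a factor $1+o(1)$ over times $O(\lambda_j)$. After replacing $u$ by $\pm u+n\pi$, we also obtain
\begin{equation}\label{slices}
u(q,x)=U_{2\lambda_1(T-q)}(x)+\sum_{j\ge2}\pm Q\Big(\frac{x}{2\lambda_j(T-q)}\Big)+o(1),\qquad x\le q.
\end{equation}
By interpolation with \eqref{conormal}, this holds with all $x\partial_x$ derivatives.

For small $q$, let $\La(q)$ be the unique $x\in[\lambda_1(T-q),4\lambda_1(T-q)]$ at which $u(q,x)=\pi/2$. It is a smooth positive function, and $\La(q)=(2+o(1))\lambda_1(T-q)$. Put
\[
U=U_{\La(q)},\qquad h=u-U,\qquad \xi=x/\La(q),\qquad\omega=\omega(\xi).
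\]
If $J\ge2$, we consider only points with $x=o(\lambda_2(T-q))$ from now on. With this convention $|h|_1=o(1)$. Differentiating $u(q,\La(q))=\pi/2$ gives
\begin{equation}\label{Lprime}
\La'=\frac{z-y}{1-y}\Big|_{x=\La}.
\end{equation}

\begin{lemma}[Behavior at the axis]\label{lem:axis}
We have $|h|_1=o(1)\,\omega$ and $\La'=o(1)$.
\end{lemma}

\begin{proof}
The function $\varphi=u-\pi$ also solves \eqref{eq}. Fix a small $q_1$, write $d=q_1-q>0$, and consider the triangle $x+d\le c\La(q_1)$. There $|\varphi|_1\le\eta$, where $\eta$ is small with $c$. Let $S$ be the supremum of $(d/x)^{7/8}|\varphi|_1$ on the triangle, which is finite. The region $x\ge d$ contributes at most $\eta$. For $x\le d$, \eqref{green} with step $d/2$ gives
\[
|\varphi|_1\lesssim x/d+\eta^2S(x/d)^{7/8}.
\]
Thus $S\lesssim1$, and so $|h|_1\lesssim\xi^{7/8}$. Together with $|h|_1=o(1)$ this proves the first claim. Then $y=o(1)\omega$, and the second claim follows from \eqref{z} and \eqref{Lprime}.
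\end{proof}

The following functions of $\xi$ will be used throughout:
\[
k=\frac{\xi^2}{1+\xi^2},\quad V=g'(U)=\frac{8\xi^2}{(1+\xi^2)^2},\quad \Theta=\frac{\xi^2(3-\xi^2)}{(1+\xi^2)^2},\quad Z=\frac{\xi-\xi^2}{1+\xi^2}.
\]
They satisfy $((\xi\partial_\xi)^2-1+V)Z=-\Theta$ and $\xi Z'+Z\cos U=-k$. The equation for $h$ is
\begin{equation}\label{h}
-\cL h=\sigma:=g(U+h)-g(U)+\La'\Theta.
\end{equation}
Since $|g(U+h)-g(U)|_1\lesssim(\sin U+|h|_1)^2|h|_1$, Lemma \ref{lem:axis} gives
\begin{equation}\label{sigma}
\begin{aligned}
|\sigma|_1&\lesssim\omega\big(|\La'|+((1+\xi)^{-2}+o(1))|h|_1\big),\\
|\sigma-Vh-\La'\Theta|_1&\lesssim\omega|h|_1^2 .
\end{aligned}
\end{equation}
As $\La'=o(1)$, we have $\omega(x'/\La(q+s))\lesssim\omega((s+x')/\La(q))$. So a factor $\omega$ in the source can be included in the majorant $\Sigma$ in \eqref{green}.

The next bound does not involve $\La'$.

\begin{lemma}[Variation of the radiation]\label{lem:N}
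For each $\eta>0$ there is $K_\eta$ such that the following holds for small $q$. If $|\cA u(q,x)|\le\bar F+Mx^{-2}$ for $x\le X$, then
\[
|D\cA u(q,x)|\le(K_\eta\La(q)+\eta M)\,x^{-3}+Cx^{-2}\min(\eta,\bar Fx)^3,\qquad x\le X.
\]
The integral of the last term over $(0,X)$ is $O(\min(\eta,\bar FX)^2\bar F)$.
\end{lemma}

\begin{proof}
By \eqref{invb} and $x|\cA u|\lesssim1$, we have $|u|_1\lesssim\bar Fx+(M/x)^{1/2}$. Also $|u|_1\le\eta$ for $x\ge K\La$ if $K$ is large. Hence
\[
|g(u)|_1\lesssim\mathbf 1_{x\le K\La}+\min\big(\eta,(M/x)^{1/2}\big)^3+\min(\eta,\bar Fx)^3 .
\]
The first two terms are nonincreasing and have integral $K\La+3\eta M$. They therefore contribute $O((K\La+\eta M)/x)$ to $\cT g(u)$. The third term is nondecreasing. Decreasing $\eta$ by a fixed factor gives the result.
\end{proof}

\section{Modulation equation}

A \emph{window} is a compact interval $I$ together with the rectangle $I\times(0,|I|]\subset\cC$. In this section we consider sequences of windows approaching $q=0$, each with a parameter $\beta\to0$, and we write $L=|\log\beta|$. The implicit constants in the conclusions depend only on $u$ and on those in the hypotheses. By contradiction, each such estimate then holds for every single window with $q$ and $\beta$ small enough.

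\subsection{Regular windows}
We first treat a bubble whose speed is under control.

\begin{definition}
A window $I$ of length $\rho$ is regular if $\La\asymp\beta\rho$, $|\La'|\lesssim\beta$ and $x|\cA h|\lesssim L\beta$ on it.
\end{definition}

\begin{proposition}[Nonlocal modulation law]\label{prop:reg}
Let $I$ be a regular window with top $q_1$. For $q\in I'$, $q'\in I$ and $x\le\rho$,
\begin{equation}\label{holder}
\begin{aligned}
|h-\La'Z|_1(q,x)&\lesssim L\beta\,\big((x+\La)/\rho\big)^{1/4},\\
|\La'(q')-\La'(q)|&\lesssim L\beta\,\big((|q'-q|+\La)/\rho\big)^{1/4}.
\end{aligned}
\end{equation}
Let $F_h(p)=\cA h(q_1,q_1-p)$ and $c_0=\sqrt e/4$. For $q_\pm\in I'$,
\begin{gather}
\Big[\int_{q+c_0\La(q)}^{q_1}\frac{\La'(q')}{q'-q}\,dq'\Big]_{q_-}^{q_+}=\int_{q_-}^{q_+}\Big(F_h-\frac{\La'^2}{2\La}\Big)dq+O(\beta^{1+\frac1{50}}),\label{law}\\
L\,[\La']_{q_-}^{q_+}=\int_{q_-}^{q_+}F_h\,dq+O(\beta\log L).\label{law0}
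\end{gather}
\end{proposition}

\begin{proof}
Rescale so that $\rho=K:=1/\beta$ and $\La\asymp1$. By \eqref{invb}, $|h|_1\lesssim L\beta$. Then \eqref{sigma} and \eqref{green} give $|h|_1\lesssim L\beta\omega$ at distance at least $1$ from the top.

\textbf{Step 1:} \emph{Momentum identity.}
Integrate \eqref{mom} over $0<x<R$, where $R\le K$ is large:
\[
\frac d{dq}\Big\{-\int_0^R\frac{1+\cos u}2\,y\,\frac{dx}x-\frac{u+\sin u}2\Big|_{x=R}\Big\}=\frac{(1+\cos u)y}{R}\Big|_{x=R}+\Pi_R,
\]
where $\Pi_R=\int_0^Rx^{-2}yz\sin u\,dx$. We have $|y|\lesssim L\beta\omega$, and by \eqref{z} $|z|\lesssim L\beta\min(x^{3/4},x^{1/2})$. Thus $|\Pi_R|\lesssim L^2\beta^2$.

Let $y_0=xh_x+h\cos U$. We expand around $U$, using $(1+\cos U)/2=k$ and $\partial_qU=2k\La'/x$. This gives
\begin{equation}\label{linmom}
\begin{aligned}
[P_R]_{q_-}^{q_+}={}&\int_{q_-}^{q_+}\Big\{\frac{2k}R(y_0+k\La')\Big|_{x=R}+\Pi_R\Big\}dq\\
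&+O\Big(L^2\beta^2\Big(\log R+\frac{|q_+-q_-|}R\Big)\Big),
\end{aligned}
\end{equation}
where $P_R=-\int_0^Rky_0\,dx/x-(kh)(q,R)$. With $f=h-\La'Z$ we have $y_0+k\La'=O(|f|_1)$ and
\begin{equation}\label{PR}
P_R=\La'\Big(\log\frac R\La+\frac12+\chi\Big(\frac R\La\Big)\Big)+O\Big(|f(q,R)|+\int_0^Rk|f|_1\frac{dx}x\Big).
\end{equation}
Here $\chi$ is an explicit function with $|\chi|_1(\xi)\lesssim1/\xi$ for $\xi\ge1$.

\textbf{Step 2:} \emph{Proof of \eqref{holder}.}
Let $d(q)=\operatorname{dist}(q,\partial I)$ and
\[
\mathcal N=\sup_{q,q'\in I,\ x\le K}d(q)^{1/4}\max\Big\{\frac{|f|_1(q,x)}{(1+x)^{1/4}},\ \frac{|\La'(q')-\La'(q)|}{(1+|q'-q|)^{1/4}}\Big\}<\infty .
\]
We must show that $\mathcal N\lesssim L\beta$. Suppose that $\mathcal N/(L\beta)\to\infty$. Choose $(q_*,q',x)$ at which one of the two quotients achieves half the supremum. Let $\varrho$ be $1+x$ or $1+|q'-q_*|$ accordingly, and let $d=d(q_*)$. Both numerators are $O(L\beta)$, so $d/\varrho\to\infty$. Put $\eps=\mathcal Nd^{-1/4}$ and
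\[
v(s)=\frac{\La'(q_*+s)-\La'(q_*)}\eps,\qquad\varphi(s,x)=\frac{(h-\La'(q_*)Z)(q_*+s,x)}\eps .
\]
For $|s|,|s'|\le d/2$ we have $x|\cA\varphi|\lesssim L\beta/\eps=o(d^{1/4})$ and
\begin{equation}\label{growth}
|v(s)-v(s')|\lesssim(1+|s-s'|)^{1/4},\qquad|\varphi-vZ|_1\lesssim(1+x)^{1/4}.
\end{equation}
By \eqref{sigma}, the equation for $Z$, and $L^2\beta^2=o(\eps)$,
\begin{equation}\label{phieq}
|\cL\varphi+V\varphi+v\Theta|_1=o(1)\,\omega .
\end{equation}

Suppose first that $\varrho\to\infty$. For $\varrho\le R\le d/2$ and $|s|\le R$, formulas \eqref{linmom} and \eqref{PR} give
\[
|v(s)|\log R\lesssim R^{1/4}+RL^2\beta^2/\eps\le R^{1/4}\big(1+o(1)L(R/K)^{3/4}\big).
\]
Since $L=\log K$, we have $L(R/K)^{3/4}\lesssim\log R$. Hence $\sup_{|s|\le R}|v|=o(R^{1/4})$, uniformly in such $R$. By \eqref{growth} and \eqref{phieq}, $|\cL\varphi|_1\lesssim1+|v|$. So \eqref{green} with step $d/2$ gives $|\varphi|_1(0,x)=o(\varrho^{1/4})$ for $x\le\varrho$. Both quotients are therefore too small, which contradicts the choice of the point.

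Suppose now that $\varrho$ is bounded. By \eqref{green}, on bounded sets
\[
|\varphi|_1+x|\cA\varphi|\lesssim\omega\,(1+|s|+x)^{1/4}.
\]
By \eqref{inv}, $(x^{1/2}\varphi)_x$ is locally uniformly H\"older continuous in $x>0$. By \eqref{phieq}, written as in \eqref{psi}, it is Lipschitz along incoming rays. So a subsequence of $(\varphi,\varphi_x)$ converges locally uniformly on $\R\times(0,\infty)$. Also $\La(q_*+s)$ tends to a constant, which we rescale to $1$.

Linearizing \eqref{Lprime} and \eqref{z} gives $v(s)=\mathfrak l\big(\varphi(s,\La\,\cdot)\big)+o(1)$, where $\mathfrak l$ is the functional \eqref{ell}. Thus $v$ converges as well. In \eqref{duh} with step $d/4$ the first term tends to zero, and the integral converges by dominated convergence. The limit $(\varphi,v)$ therefore solves \eqref{eternal} and satisfies \eqref{growth}.

By Lemma \ref{lem:liouville}, each difference $(\varphi,v)(\cdot+\tau)-(\varphi,v)$ is a constant multiple of $(Z,1)$. The multiple is zero because $v$ grows sublinearly. Hence $(\varphi,v)$ is independent of $s$, and by the same lemma it equals $v(0)(Z,1)=0$. This again contradicts the choice of the point.

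\textbf{Step 3:} \emph{Proof of \eqref{law} and \eqref{law0}.}
We use \eqref{linmom} with $R=K^{9/10}$. In this step $\approx$ means equality up to $O(\beta^{1+1/50})$. By \eqref{PR} and \eqref{holder},
\begin{equation}\label{m1}
P_R\approx\La'\big(\log(R/\La)+\tfrac12\big).
\end{equation}
Interpolating \eqref{holder} with $|f|_1\lesssim L\beta\omega$, and using \eqref{z}, we get
\begin{align*}
|y+k\La'|&\lesssim L\beta K^{-1/36}\min(x^{2/3},x^{1/4}),\\
|z-k\La'|&\lesssim L\beta K^{-1/36}\min(x^{2/3},x^{1/2}).
\end{align*}
Since $\int_0^\infty x^{-2}k^2\sin U\,dx=1/(2\La)$, it follows that
\begin{equation}\label{m2}
\int_{q_-}^{q_+}\Pi_R\,dq\approx-\int_{q_-}^{q_+}\frac{\La'^2}{2\La}\,dq .
\end{equation}

In the remaining term of \eqref{linmom} we may replace $k$ by $1$ and $y_0$ by $\partial_x(xh)$. We compute $\partial_x(xh)$ from \eqref{inv} and \eqref{duh}, starting at the top. By \eqref{sigma}, $|\sigma+\La'|_1\lesssim L\beta x^{-1/4}$. Also $\cT1=1$, and
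\[
\frac1\pi\int_0^R\frac{x^{1/2}\,dx}{(R-x)^{1/2}(x+s)^2}=\frac R2\,s^{-1/2}(R+s)^{-3/2}.
\]
Therefore
\[
\frac2R\,\partial_x(xh)(q,R)=\widetilde F(q)-\int_0^{q_1-q}\frac{\La'(q+s)\,ds}{s^{1/2}(R+s)^{3/2}}+O(L\beta R^{-5/4}).
\]
Here $\widetilde F$ is the convolution of $F_h$ with a probability measure on $[0,R]$. Since $|F_h|\lesssim L\beta/K$ near $I'$, we have $\int\widetilde F\approx\int F_h$. Let $\kappa_R(s)=\frac2R\big(1-\sqrt{s/(R+s)}\big)$. Then $\kappa_R(0)=2/R$ and $\kappa_R'=-s^{-1/2}(R+s)^{-3/2}$, so
\begin{equation}\label{m3}
\int_{q_-}^{q_+}\frac2R\big(\partial_x(xh)+\La'\big)dq\approx\int_{q_-}^{q_+}F_h\,dq-\Big[\int_0^{q_1-q}\La'(q+s)\kappa_R(s)\,ds\Big]_{q_-}^{q_+}.
\end{equation}
For $S\ge R$ we have $\kappa_R(S)=1/S+O(R/S^2)$ and $\int_0^S\kappa_R=\log(4S/R)-1+O(R/S)$. With \eqref{holder} this gives
\begin{equation}\label{m4}
\int_0^{q_1-q}\La'(q+s)\kappa_R\,ds\approx\int_{c_0\La}^{q_1-q}\La'(q+s)\frac{ds}s+\La'\Big(\log\frac{4c_0\La}R-1\Big).
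\end{equation}
Insert \eqref{m1}--\eqref{m4} into \eqref{linmom}. The local terms add up to $\La'(\log 4c_0-\frac12)=0$, which proves \eqref{law}.

Finally, the integral on the left of \eqref{law} equals
\[
L\La'+O\Big(\beta+\int_1^K\min\big(\beta,L\beta(s/K)^{1/4}\big)\frac{ds}s\Big)=L\La'+O(\beta\log L),
\]
and $\int\La'^2/\La\lesssim\beta$. This proves \eqref{law0}.
\end{proof}

\subsection{Admissible windows}
We now drop the lower bound on $\La$ and the bound on $\La'$.

\begin{definition}
A window $I$ of length $\delta$ is admissible with size $M=\beta\delta$ if, on it,
\[
\La\lesssim M,\qquad|\cA u|\lesssim M(x^{-2}+L\delta^{-2}).
\]
Its force is $F(p)=\cA u(q_1,q_1-p)$, where $q_1$ is the top of $I$.
\end{definition}

We have $\partial_x\cA U=-x^{-2}\cT g(U)=O(\La x^{-3})$, and hence $|\cA U|\lesssim\La x^{-2}$. So $\cA h$ obeys the same bound as $\cA u$ on an admissible window.

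\begin{proposition}[Gradient bound]\label{prop:adm}
Let $I$ be admissible. For $q\in I'$ and $x\le\delta$,
\begin{equation}\label{grad}
|\La'|\lesssim\beta(\La/M)^{1/4},\qquad|h|_1+x|\cA h|\lesssim L\beta .
\end{equation}
If $\La\gtrsim M$ on $[q_-,q_+]\subset I'$, then
\begin{equation}\label{law1}
L\,[\La']_{q_-}^{q_+}=\int_{q_-}^{q_+}F\,dq+O(\beta\log L).
\end{equation}
\end{proposition}

\begin{proof}
Rescale so that $\delta=1$. For a large constant $K_0$ put
\[
b(q)=|\La'(q)|+\sup_{x\le K_0\La(q)}|h|_1(q,x).
\]

\textbf{Step 1:} \emph{Control outside the bubble.}
Suppose that $\operatorname{dist}(q_*,\partial I)\ge2d$ and that $b(q)\lesssim b_*(1+|q-q_*|/\rho)^{1/3}$ for $|q-q_*|\le d$, where $b_*,\rho>0$. Write $d_q=q_*+d-q$. We claim that for $|q-q_*|<d$ and $x\le1$,
\begin{equation}\label{neck}
x|\cA h|\lesssim\Psi(q,x):=b_*\Big(1+\frac{x+|q-q_*|}\rho\Big)^{1/3}+M(d_q^{-4/3}+L)x^{1/3}.
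\end{equation}
Let $S=\sup x|\cA h|/\Psi<\infty$. By \eqref{invb}, $|h|_1\lesssim S\Psi$. For $x\ge d_q$, \eqref{neck} follows from admissibility. For $x\le d_q$ we use \eqref{green} with step $d_q/2$. The first term there is $O(xM(d_q^{-2}+L))=O(\Psi)$. By \eqref{sigma},
\[
|\sigma|_1\lesssim b+(K_0^{-2}+o(1))S\Psi .
\]
Also $\Psi(q+s,x')\lesssim\Psi(q,s+x')$ for $s\le d_q/2$. Hence $S\le C+C'(K_0^{-2}+o(1))S$, with $C'$ absolute. Choosing $K_0$ large proves the claim.

\textbf{Step 2:} \emph{Point selection.}
Let $G=bM^{-3/4}\La^{-1/4}$. Let $q_*$ maximize $\operatorname{dist}(q,\partial I)G(q)$, and put $2d=\operatorname{dist}(q_*,\partial I)$. A star denotes the value at $q_*$. Suppose that $dG_*\to\infty$. Set
\[
\rho=\La_*/b_*=(\La_*/M)^{3/4}G_*^{-1}=o(d),\qquad L_*=|\log b_*| .
\]
By Lemma \ref{lem:axis}, $L_*\to\infty$. For $|q-q_*|\le d$ we have $G\le2G_*$, and so $|(\La^{3/4})'|\le\frac32\La_*^{3/4}/\rho$. Thus the hypothesis of Step 1 holds, and $\La\asymp\La_*$ on the window $I_*$ of length $\rho$ centered at $q_*$.

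We have $M\rho^{1/3}=b_*G_*^{-4/3}$. Also $L\le L_*+\log G_*+O(1)$, because $b_*\lesssim G_*M$. So on $I_*$, \eqref{neck} gives
\[
x|\cA h|\lesssim b_*\big(1+(dG_*)^{-4/3}+LG_*^{-4/3}\big)=o(L_*b_*).
\]
Hence $I_*$ is regular with parameter $b_*$, and \eqref{law0} shows that $\La'=\La'_*+o(b_*)$ on $I_*'$. By \eqref{holder}, $b=c_1|\La'|+o(b_*)$ there, where $c_1=1+\sup_{\xi\le K_0}|Z|_1$. Therefore $b=(1+o(1))b_*$ on $I'_*$, and $|\La_*'|\gtrsim b_*$.

At one of the points $q_*\pm\rho/4$ we then have $\La\le(1-c)\La_*$, and so $G\ge(1+c')G_*$. Its distance to $\partial I$ is $(1+o(1))2d$. This contradicts the maximality. Hence $\operatorname{dist}(q,\partial I)\,G\lesssim1$.

\textbf{Step 3:} \emph{Conclusion.}
Step 2, and then Step 1 with $b_*=M$ and $\rho=1$, give \eqref{grad} at all points at distance at least $1/8$ from $\partial I$. If $\La\gtrsim M$ on $[q_-,q_+]$, this interval is covered by the middle halves of boundedly many regular windows of length $\asymp1$. By Lemma \ref{lem:N} and the bound on $\cA U$, their functions $F_h$ differ from $F$ by $O(M)$ there. So \eqref{law0} gives \eqref{law1}.
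\end{proof}

\subsection{Nondegeneracy and the number of bubbles}
Equation \eqref{law1} is useful only where $\La\gtrsim M$. We now show that a nonzero force produces such points.

\begin{proposition}[Nondegeneracy]\label{prop:nondeg}
Let $I$ be admissible, and suppose that $|F|\gtrsim LM\delta^{-2}$ on $I'$. Then $\sup_I\La\gtrsim M$.
\end{proposition}

\begin{proof}
Take $\delta=1$ and suppose that $\sup_I\La=o(M)$. For $j\ge2$, let $I_j$ be the concentric window of length $\delta_j=4^{-j}$. Let $K_1=64K_{1/64}$ and $M_j=64^{-j}M_0$. Consider the two statements
\begin{equation}\label{Pj}
|\cA u(q,x)-F(q-x)|\le\eps_jLM+K_1M_jx^{-2},\qquad\La\le M_j\qquad\text{on }I_j.
\end{equation}
Integrate Lemma \ref{lem:N} from the top of $I$, with $\eta\to0$ slowly. This gives \eqref{Pj} for $j=2$, with some $M_0=o(M)$ and $\eps_2=o(1)$.

Suppose that \eqref{Pj} holds for $j$. Integrate Lemma \ref{lem:N}, with $\eta=1/64$, over a step $\delta_{j+1}$. This gives the first statement for $j+1$, with
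\[
\eps_{j+1}=\eps_j+C\Big(\frac{M_j}{LM\delta_j^2}+(LM\delta_j)^2\Big).
\]
Thus $\eps_j=o(1)$ uniformly in $j$. Since $\La>0$, the second statement eventually fails. So there is $j$ for which \eqref{Pj} holds and $\La(q_*)>M_j/64$ at some $q_*\in I_{j+1}$.

Define a small $\beta_1$ by $\beta_1^2|\log\beta_1|=LMM_j$, and put $\rho=M_j/\beta_1$. Then $LM=|\log\beta_1|M_j\rho^{-2}$. Moreover
\[
(M_j/\delta_j)^2|\log(M_j/\delta_j)|\lesssim M_jM_0|\log M_0|=o(LMM_j),
\]
so $\rho=o(\delta_j)$. For each fixed $R$, the window of length $R\rho$ centered at $q_*$ is admissible with size $M_j$. Its force is $F+o(LM)$ on its middle half.

By Proposition \ref{prop:adm}, a subsequence of $\La(q_*+\rho s)/M_j$ converges to a function $w:\R\to[0,1]$ with $w(0)>0$. Locally $|w'|\lesssim w^{1/4}$. On $\{w>0\}$ we have $\pm w''\ge c>0$, with a fixed sign. The component of $\{w>0\}$ containing $0$ is bounded, because $w$ is bounded. On this component $w'$ is strictly monotone and tends to zero at both ends, which is impossible.
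\end{proof}

\begin{corollary}\label{cor:one}
We have $J=1$.
\end{corollary}

\begin{proof}
Suppose that $J\ge2$. Take $q_n\to0$ and $\mu=2\lambda_2(T-q_n)$. By \eqref{slices}, \eqref{conormal} and dominated convergence, $\mu\,\cA u(q_n+\mu s,\mu x)\to\pm\cA Q(x)$ locally uniformly in $s\in\R$ and $x>0$. The function $\cA Q$ is continuous at $0$, with value $8$.

Let $\beta\to0$ slowly, and take the windows centered at $q_n$ with $\delta=L\beta\mu$ and $M=\beta\delta$. Then $LM\delta^{-2}=1/\mu$ and $\La=o(M)$. For $M\le x\le\delta$ we have $|\mu\cA u\mp8|\le1$. For $x\le M$ we have $|\cA u|\lesssim1/x\le Mx^{-2}$. This contradicts Proposition \ref{prop:nondeg}.
\end{proof}

From now on, all the estimates above are available in the whole of $\cC$ near $q=0$.

\section{Exclusion of flat blow-up}

Define the order of vanishing of the scale by
\[
\nu=\sup\{a:\La=O(q^a)\}\in[1,\infty].
\]
The goal of this section is to prove that $\nu<\infty$. We denote by $\bar q$ a small fixed number.

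\subsection{Propagation of bounds to the axis}
The following lemma supplies admissible windows.

\begin{lemma}\label{lem:env}
\textup{(i)} Suppose that $\La\lesssim\mu$ and that $\mu(q)q^{-a}$ is nonincreasing for some $a<2$. Then $|\cA u|\lesssim\mu(q)x^{-2}$.

\textup{(ii)} Let $N\ge10$ and $q_1\le\bar q$. Let $\mu>0$ and $\bar F\ge0$ be functions on $(0,q_1]$ that change by a bounded factor on each interval $[q,(1+2/N)q]$. Suppose that $\La\lesssim\mu$ and $\mu(q_1)\gtrsim q_1/N$. If $|\cA u|\lesssim\bar F+\mu x^{-2}$ for $q/N<x\le q\le q_1$, then the same bound holds for $0<x\le q\le q_1$, with a constant independent of $N$ and $q_1$.
\end{lemma}

\begin{proof}
In each case let $S$ be the best constant in the claimed bound on $\{q\ge q_{\min}\}$. It is finite because $x|\cA u|\lesssim1$. We bound it independently of $q_{\min}>0$.

(i) Integrate Lemma \ref{lem:N} from a fixed small slice. Near that slice the claim is trivial. Away from it, the initial term is $O(1)\lesssim\mu q^{-2}$, and
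\[
\int_0^\infty\frac{\mu(q)(1+s/q)^a}{(x+s)^3}\,ds\lesssim\frac{\mu(q)}{x^2}\qquad\text{for }x\le q.
\]
Thus $S\le C_\eta+C\eta S$, and we take $\eta$ small.

(ii) Let $x\le q/N$. If $(1+2/N)q>q_1$, then $|\cA u|\lesssim1/x\lesssim\mu x^{-2}$. Otherwise integrate Lemma \ref{lem:N} over a step $2q/N$, which ends in the region covered by the hypothesis. Again $S\le C_\eta+C\eta S$.
\end{proof}

\subsection{Holomorphic extension of the radiation}
Write $A(q,p)=\cA u(q,q-p)$, and let $\alpha_n(q)$ be its Taylor coefficients at $p=0$. Put
\[
\Delta_N(q)=\{p\in\mathbb C:|p|<(1-1/N)q\}.
\]
We continue to write $x=q-p$. Two elementary facts will be used.

First, suppose that $\varphi$ is integrable on $(0,q)$ and has a bounded holomorphic extension to $\Delta_N(q)$. Then $\int_0^x(x-x')^{\pm1/2}\varphi\,dx'$ also extends holomorphically. Indeed, one integrates along the real axis up to $x_0=q/N$, and then along the segment from $x_0$ to $x$. On this path $\operatorname{Re}(x-x')>0$. So the definitions of $\cT$ and $\cA$, and the formulas \eqref{inv}, remain valid on the disc.

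Second, in the variables $(q,p)$, equation \eqref{psi} gives for $q<q'$
\begin{equation}\label{goursat}
\psi(q,p)=\psi(q,0)+\psi(q',p)-\psi(q',0)+\int_q^{q'}\!\!\int_0^px^{-3/2}\big(\tfrac34u-g(u)\big)\,dp''dq''.
\end{equation}
The integrand vanishes for $\psi=0$. It is Lipschitz in $\psi$, with constant $C|x|^{-2}$, as long as $u$ stays bounded.

Suppose that $\psi(q',\cdot)$ is holomorphic on $|p|<q$. For $p\in\Delta_N(q)$ we have $\int_0^{|p|}(q''-a)^{-2}da\le N/q$. So Picard iteration in $q''\in[q,q']$ gives a holomorphic solution on $\Delta_N(q)$, with
\begin{equation}\label{picard}
|\psi|\le3e^{CN(q'-q)/q}\Big(\sup_{[q,q']}|\psi(\cdot,0)|+\sup_{|p|<q}|\psi(q',p)|\Big),
\end{equation}
provided that this bound keeps $|u|\le1$. For real $p$ it is the given solution, by uniqueness.

\begin{definition}
Let $N\ge10$, $0<\gamma\le N$ and $q_1\le\bar q$. We say that $\mathbf P(N,\gamma,q_1)$ holds if, for every $q\le q_1$, the function $A(q,\cdot)$ extends holomorphically to $\Delta_N(q)$ and
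\[
\La(q)/q+q\sup_{\Delta_N(q)}|A(q,\cdot)|\le\eps(q):=(q/q_1)^\gamma .
\]
\end{definition}

In the next lemma it is essential that all losses are polynomial in $N$. The constants $C$ in powers of $N$ do not depend on $N$, $\gamma$ or $q_1$.

\begin{lemma}[Moment equations]\label{lem:mom}
Assume $\mathbf P(N,\gamma,q_1)$. Put $\kappa=1-\frac1{4N}$ and $q_2=N^{-C/\gamma}q_1$, with $C$ large. For $q\le q_2$, the function $A$ extends holomorphically to $\Delta_{4N}(q)$, and $|\La'|\le N^C\eps$. Moreover, for all $n\ge0$,
\begin{gather}
|\alpha_n|\le N^Cq^{-1}(\kappa q)^{-n},\label{alpha0}\\
\big|\alpha_n'-(n+1)(n+2)\La q^{-n-3}\big|\le N^C\eps^{3/2}q^{-2}(\kappa q)^{-n}.\label{alpha}
\end{gather}
\end{lemma}

\begin{proof}
Since $\gamma\le N$, Lemma \ref{lem:env}(ii) applies with $\mu=q\eps$ and $\bar F=0$. It gives $|\cA u|\lesssim q\eps x^{-2}$. For $q\le q_2$ we have $\eps\le N^{-C}$. So the window of length $q/N$ centered at $q$ is admissible, with the small parameter $\beta=N\eps$. By \eqref{grad},
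\begin{equation}\label{hsmall}
|\La'|\lesssim N\eps,\qquad|h|\lesssim N\eps^{3/4}\quad\text{for }x\le q/N .
\end{equation}

On the real part of the path we have $|\cA u|\lesssim\min(x^{-1},q\eps x^{-2})$. So the second formula in \eqref{inv} extends $u$ to $\Delta_N$, with $|u|\lesssim N\eps^{1/2}$, for all $q\le q_1$. Take $q'=(1+2/N)q$, so that $\Delta_N(q')\supset\{|p|<q\}$. Apply \eqref{picard} with $16N$ in place of $N$. The exponential factor is bounded. Hence $u$ extends to $\Delta_{16N}(q)$ for $q\le q_2$, with
\[
|u|\lesssim N^{3/2}\eps^{1/2}\ll1 .
\]
By Cauchy's estimates, $|A|\le N^C/q$ on $\Delta_{4N}(q)$. This proves \eqref{alpha0}.

Next, at fixed $p$,
\[
\partial_qA=-x^{-3/2}\partial_xH,\qquad H(x)=\int_0^x(x-x')^{-1/2}g(u)\,dx'.
\]
Let $p\in\Delta_{8N}(q)$, and split $H$ at $x_0=q/(16N)$. The complex segment contributes $O(N^C\eps^{3/2}q^{1/2})$, since $g(u)=O(u^3)$. On the real segment $|x-x'|\ge x_0$. There \eqref{hsmall} gives
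\[
\int_0^{x_0}|g(u)-g(U)|\lesssim\int_0^{x_0}(\sin^2U+h^2)|h|\le N^Cq\eps^{3/2}.
\]
We also have $\int_0^\infty xg(U)\,dx\lesssim\La^2$, and the static equation gives
\[
\int_0^\infty g(U)\,dx=\big[xU-x^2U_x\big]_0^\infty=4\La .
\]
Therefore $H=4\La x^{-1/2}+O(N^C\eps^{3/2}q^{1/2})$ on $\Delta_{8N}(q)$. It follows that
\[
\partial_qA=2\La(q-p)^{-3}+O(N^C\eps^{3/2}q^{-2})\qquad\text{on }\Delta_{4N}(q).
\]
Taking Taylor coefficients gives \eqref{alpha}.
\end{proof}

We shall integrate these equations as follows. In the setting of the lemma, let $\gamma'\in(0,3\gamma/2]$ be a non-integer. Suppose that $\La/q\le B(q/q_1)^{\gamma'}$ for $q\le q_2$, where $B\ge1$. Since $(n+1)(n+2)\kappa^n\lesssim N^2$, \eqref{alpha} gives
\[
|\alpha_n'|\le N^CB(q/q_1)^{\gamma'}q^{-2}(\kappa q)^{-n}.
\]
If $n+1<\gamma'$, we integrate from $0$. If $n+1>\gamma'$, we integrate from $q_2$, using \eqref{alpha0} and $(q_1/q_2)^{\gamma'}\le N^C$. Summing the Taylor series, we find that for $q\le q_2$ and $p\in\Delta_{2N}(q)$,
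\begin{equation}\label{sum}
q\,\Big|A(q,p)-\sum_{n+1<\gamma'}\alpha_n(0+)p^n\Big|\le\frac{N^CB}{\operatorname{dist}(\gamma',\mathbb Z)}\Big(\frac q{q_1}\Big)^{\gamma'}.
\end{equation}

\begin{lemma}[The radiation vanishes with the scale]\label{lem:order}
Let $1<\nu\le\infty$, $0<\gamma<\nu-1$ and $N\ge\max(10,\gamma)$. Then $\mathbf P(N,\gamma,q_1)$ holds for small $q_1$. In particular $\alpha_n(0+)=0$ whenever $n<\nu-2$.
\end{lemma}

\begin{proof}
In this proof constants may depend on $N$. A bound $O(q^\gamma)$ implies the bound $(q/q_1)^\gamma$ once $q_1$ is small.

\textbf{Step 1:} \emph{A first positive exponent.}
Choose $\gamma_0\in(0,\frac12)$ with $1+2\gamma_0<\nu$. By Lemma \ref{lem:env}(i) and \eqref{invb},
\begin{equation}\label{real}
|u|_1\lesssim q^{\gamma_0}(q/x)^{1/2}\qquad\text{on }\cC .
\end{equation}

We now use the hypothesis on the data. By the Cauchy--Kovalevskaya theorem and uniqueness, $u$ extends as an analytic solution near $(t,r)=(0,T)$. So $\psi(2T,p)$ is holomorphic near $p=0$.

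Consider \eqref{goursat} with $q'=2T$ on the set $\{0<q\le2T,\ |p|<cq\}$, in the norm $\sup q^{-1/2-\gamma_0}|\psi|$. The data terms are bounded in this norm, by \eqref{real} and because $\psi(2T,p)-\psi(2T,0)=O(|p|)$. On a ball in this norm $u$ is bounded, and
\[
\int_q^{2T}|p|\,q''^{\,\gamma_0-3/2}\,dq''\lesssim c\,q^{1/2+\gamma_0}.
\]
So \eqref{goursat} is a contraction for small $c$. Hence $u$ is holomorphic and $O(q^{\gamma_0})$ on $|p|<cq$. By \eqref{picard} with $q'=q/c$, the same is true on $\Delta_{4N}(q)$ for small $q$. With \eqref{real} this gives $|A|\lesssim q^{\gamma_0-1}$ on $\Delta_N(q)$. Thus $\mathbf P$ holds with exponent $\gamma_0$.

\textbf{Step 2:} \emph{Raising the exponent.}
Assume $\mathbf P$ with exponent $\gamma_1$, and let $\gamma'<\min(3\gamma_1/2,\nu-1)$ be a positive non-integer. We claim that the polynomial in \eqref{sum} vanishes. Finitely many repetitions of this step then prove the lemma.

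If the claim fails, then $A=cp^n+o(q^n)$ on $\Delta_N(q)$, with $c\ne0$ and $n+2<\nu$. Apply Lemma \ref{lem:env}(ii) with $\bar F=q^n$ and $\mu=q^{n+2}/|\log q|$. It shows that the windows $[q/2,q]$ are admissible with size $M=\mu(q)$. Their force satisfies $|F|\gtrsim q^n\asymp LMq^{-2}$ on the middle half, whereas $\La=o(M)$. This contradicts Proposition \ref{prop:nondeg}.
\end{proof}

\subsection{Finite order of vanishing}

\begin{proposition}[No flat blow-up]\label{prop:noflat}
We have $\nu<\infty$.
\end{proposition}

\begin{proof}
Suppose that $\nu=\infty$. By Lemma \ref{lem:order}, $\alpha_n(0+)=0$ for every $n$, and $\mathbf P(16,16,q_1)$ holds for some $q_1$. We claim that for every real $N\ge16$,
\begin{equation}\label{induct}
\mathbf P(N,N,q_1)\ \Longrightarrow\ \mathbf P\big(\tfrac98N,\tfrac98N,N^{-C/N}q_1\big).
\end{equation}

Choose an integer $n$ with $\frac32N-2\le n+1\le\frac32N-1$. Then $\kappa^{-n}\lesssim1$ and $(q_1/q_2)^{n+1}\le N^C$. The error in \eqref{alpha} is integrable at $0$. Integrating \eqref{alpha} over $(0,q_2)$ and using \eqref{alpha0}, we get
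\begin{equation}\label{moment}
\int_0^{q_2}\La(q)\,q^{-n-3}\,dq\le N^Cq_1^{-n-1}.
\end{equation}

The integrand is positive, so this bound can be localized. Let $q\le q_2$. On $(0,q]$ we have $|\La'|\le N^C\eps(q)$. Thus $\La\ge\La(q)/2$ on an interval of length $\La(q)/(2N^C\eps(q))$ ending at $q$. Restricting \eqref{moment} to this interval gives
\[
(\La(q)/q)^2\le N^C\eps(q)(q/q_1)^{n+1}\le N^C(q/q_1)^{\frac52N-2}.
\]

Take $\gamma'\in\frac12+\mathbb Z$ with $\frac54N-2\le\gamma'\le\frac54N-1$. Then $\gamma'\ge\frac98N$, and \eqref{sum} applies with $B=N^C$. The polynomial there is zero. So for $q\le q_2$,
\[
\La/q+q\sup_{\Delta_{2N}(q)}|A|\le N^C(q/q_1)^{\frac98N}.
\]
This proves \eqref{induct}.

Iterate \eqref{induct} with $N_j=16(9/8)^j$. Since $\sum N_j^{-1}\log N_j<\infty$, the thresholds decrease to a limit $q_\infty>0$. For $q<q_\infty$ we obtain $\La(q)\le q(q/q_\infty)^{N_j}\to0$. This contradicts $\La(q)>0$.
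\end{proof}

\section{Proof of the main theorem}

By Corollary \ref{cor:one} and the relation $\La(T-t)=(2+o(1))\lambda(t)$, it remains to find the asymptotics of $\La$. By Proposition \ref{prop:noflat}, $1\le\nu<\infty$.

\subsection{The exponent is an integer}
If $\nu>1$, apply Lemmas \ref{lem:order} and \ref{lem:mom} with $\gamma$ close to $\nu-1$ and $N$ fixed. For some $\eps_0>0$ and all $n$, we get
\begin{equation}\label{alpha2}
\big|\alpha_n'-(n+1)(n+2)\La q^{-n-3}\big|\lesssim q^{\nu-3+\eps_0}(\kappa q)^{-n}.
\end{equation}
Put $\alpha=\alpha_{\nu-2}$ if $\nu\in\{2,3,\dots\}$, and $\alpha=0$ otherwise. After decreasing $\bar q$, define on $(0,\bar q]$
\[
Y(q)=\frac{\La(q)}{q^\nu}+\frac{|\alpha(q)|}{|\log q|},\qquad Y^*(q)=\sup_{q'\le\bar q}Y(q')\min\Big(\frac q{q'},\frac{q'}q\Big)^{\theta}.
\]
Here $\theta>0$ is fixed. It is small compared with $\eps_0$ and with the distance from $\nu$ to the integers other than $\nu$.

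For every $a>0$, $Y$ is $O(q^{-a})$ but not $O(q^a)$. Hence the supremum is attained, $Y^*=O(q^{-a})$, and $Y^*/q^\theta\to\infty$. By construction $Y^*(sq)\le\max(s,1/s)^\theta\,Y^*(q)$. If $\nu=1$, then $Y^*\to0$.

Let $\mu=q^\nu Y^*$. We claim that the windows $[q/2,q]$ are admissible with size $\mu(q)$, and that on their middle halves
\begin{equation}\label{force}
F(p)=\alpha(q)p^{\nu-2}+O(\mu/q^2),\qquad\text{where }|q\alpha'|\lesssim Y^*.
\end{equation}
For $\nu=1$ this is Lemma \ref{lem:env}(i). For $\nu>1$, integrate \eqref{alpha2} from $0$ if $n<\nu-2$, and from $\bar q$ if $n>\nu-2$. This gives $A=\alpha p^{\nu-2}+O(\mu/q^2)$ on $\Delta_N(q)$. Then apply Lemma \ref{lem:env}(ii) with $\bar F=\mu q^{-2}|\log q|$, noting that $|\log(\mu/q)|\asymp|\log q|$.

Take any sequence $q_j\to0$. By Proposition \ref{prop:adm}, along a subsequence and locally uniformly in $s>0$,
\[
\frac{\La(q_js)}{\mu(q_j)}\to w(s),\qquad\frac{\alpha(q_js)}{Y^*(q_j)\,|\log(\mu(q_j)/q_j)|}\to a,
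\]
where $a$ is a constant. The limit satisfies
\[
0\le w\le s^\nu\max(s,1/s)^\theta,\qquad|w'|\lesssim w^{1/4}\text{ locally},\qquad w''=as^{\nu-2}\text{ on }\{w>0\}.
\]

Suppose that $a=0$. Then $w$ is affine on each component of $\{w>0\}$, and $w=w'=0$ at any endpoint in $(0,\infty)$. So $w$ is affine on $(0,\infty)$. The growth bound gives $w=cs$ if $\nu=1$, and $w=0$ if $\nu>1$.

Suppose that $a\ne0$. Then $w'$ is strictly monotone on each component, so no component has both endpoints in $(0,\infty)$. By Proposition \ref{prop:nondeg}, $w$ does not vanish identically on any interval $[s/2,s]$. Hence one component starts at $0$. On it, the growth bound forces $w=as^\nu/(\nu(\nu-1))$. Thus $a>0$, and this formula holds for all $s$.

In all cases $w(s)s^{-\nu}$ is constant. Therefore
\begin{equation}\label{slow}
Y(sq)=Y(q)+o(Y^*(q))\qquad\text{locally uniformly in }s>0.
\end{equation}

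Let the supremum defining $Y^*(q)$ be attained at $q'$. Then $q'\to0$ as $q\to0$, because $Y^*/q^\theta\to\infty$. For $q''$ between $q$ and $q'$,
\[
Y(q'')\le Y^*(q'')=Y(q')\min(q'/q'',q''/q')^\theta .
\]
In particular $Y^*(q')=Y(q')$. Comparing with \eqref{slow} at $q'$, we find that $q'/q\to1$. Hence $Y=(1+o(1))Y^*$, and the case $a=0$, $w=0$ does not occur.

It follows that $\nu=\ell$ is a positive integer. Moreover $m:=\La q^{-\ell}\asymp Y^*$ is slowly varying, that is, $m(sq)/m(q)\to1$ locally uniformly in $s$. From now on
\[
L=\log(q/\La),\qquad\tau=|\log q|.
\]

\subsection{The quantized rates}
Let $\ell\ge2$. We have just seen that $\alpha>0$ and $\alpha/L\asymp m$. Also $L=(\ell-1+o(1))\tau$. By \eqref{force}, $\alpha/L$ changes by a factor $1+O(1/L)$ on each dyadic interval. Then \eqref{law1} gives
\[
\La'(q)-\La'(q/2)=\frac{\alpha(q)}{L(q)}\Big(1+O\Big(\frac{\log L}L\Big)\Big)\int_{q/2}^qp^{\ell-2}\,dp .
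\]
We sum this over $q,q/2,q/4,\dots$ and integrate once. The series converge geometrically, and we obtain
\begin{equation}\label{Lalpha}
\La=\frac{\alpha\,q^\ell}{\ell(\ell-1)L}\Big(1+O\Big(\frac{\log L}L\Big)\Big).
\end{equation}
Insert this into \eqref{alpha2} with $n=\ell-2$:
\[
\frac{d\log\alpha}{d\tau}=-\frac1L+O\Big(\frac{\log\tau}{\tau^2}\Big).
\]
Thus $\log\alpha=O(\log\tau)$, and \eqref{Lalpha} gives $L=(\ell-1)\tau+O(\log\tau)$. The right side is then $-\frac1{(\ell-1)\tau}$ up to an integrable error. So $\alpha=(c+o(1))\tau^{-1/(\ell-1)}$ with $c>0$, and \eqref{Lalpha} becomes \eqref{quant}.

\subsection{The stable rate}
Let $\ell=1$, so that $m=\La/q$ and $L=|\log m|$. By \eqref{grad} and Lemma \ref{lem:env}(i), we have $|\La'|\lesssim m$, and $|h|_1+x|\cA h|\lesssim Lm$ for $x\le q$. So the windows $[q/2,q]$ are regular with $\beta=m$.

By \eqref{law1} and \eqref{force}, $\La'(q')-\La'(q)=O(m\log L/L)$ for $q'\asymp q$. We also have
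\begin{equation}\label{mean}
\La'-m=\int_0^1\big(\La'(q)-\La'(sq)\big)ds .
\end{equation}
Hence $\La'-m=O(m\log L/L)$. Here and below, distant scales are controlled by $m(sq)\lesssim\max(s,1/s)^\theta m(q)$.

\textbf{Step 1:} \emph{The law with a fixed top.}
By \eqref{sigma}, $|\sigma+\La'|_1\lesssim Lm((1+\xi)^{-2}+Lm)$. Thus $\cT\sigma=-\La'+O(m^{3/2})$ for $x\asymp q$. For the window with top $q_1$ and $p$ in its middle half, \eqref{duh} then gives
\[
F_h(p)=-\int_{q_1}^{\bar q}\frac{\La'(q')}{(q'-p)^2}\,dq'+O(m^{3/2}/q_1).
\]
So \eqref{law} holds with $q_1$ replaced by $\bar q$ and with $F_h$ omitted. Define
\[
\mathcal M(q)=\int_{q+c_0\La}^{\bar q}\frac{\La'(q')}{q'-q}\,dq'-\int_q^{\bar q}\frac{\La'(q')}{q'}\,dq'.
\]
We have
\[
\frac{\La'}q-\frac{\La'^2}{2\La}=\frac1q\Big(\frac m2-\frac{(\La'-m)^2}{2m}\Big).
\]
Therefore, for $q_-\asymp q_+$,
\begin{equation}\label{M1}
[\mathcal M]_{q_-}^{q_+}=\int_{q_-}^{q_+}\frac m{2q}\,dq+O(mL^{-3/2}).
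\end{equation}
On the other hand,
\begin{equation}\label{M2}
\mathcal M=\int_{q+c_0\La}^{\bar q}\frac{q\,\La'(q')}{q'(q'-q)}\,dq'+O(m^2)=\La'(q)\big(L+\log4-\tfrac12\big)+o(m).
\end{equation}
To see the last equality, replace $\La'(q')$ by $\La'(q)$. For $q'=q+s\le2q$, the difference is $O(\min(m\log L/L,\ Lm(s/q)^{1/4}))$ by \eqref{holder}, and it contributes $O(m(\log L)^2/L)$. The range $q'\ge2q$ contributes $o(m)$ by dominated convergence.

\textbf{Step 2:} \emph{Integration.}
The variation of $L$ on a dyadic interval is $o(1)$. So \eqref{M1} and \eqref{M2} give
\[
\La'(q)-\La'(sq)=\frac m{2L}\big(|\log s|+o(1)\big),
\]
locally uniformly in $s\in(0,1]$. Summing over dyadic intervals, this difference is $O(s^{-1/2}m/L)$ for all $s\le1$. By \eqref{mean}, $\La'=m+(1+o(1))m/(2L)$. Hence
\[
\mathcal M=m\log(4/m)+o(m).
\]

Let $S(q)=\int_0^qm\,dq'/(2q')$. Since $\mathcal M\to0$, summing \eqref{M1} over dyadic intervals shows that $S$ is finite and $S=(1+o(1))\mathcal M$. As $S$ is increasing, it follows that $L(q')\gtrsim L(q)$ for $q'\le q$. Summing \eqref{M1} again gives $\mathcal M=S(1+O(L^{-3/2}))$. Therefore $S=m\log(4/m)+o(m)$.

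Define a small $\tilde m$ by $\tilde m\log(4/\tilde m)=S$, and put $X=\log(4/\tilde m)-1$. Then $m=\tilde m(1+o(1/X))$. The identity $qS'=m/2$ becomes
\[
X\frac{dX}{d\tau}=\frac m{2\tilde m}=\frac12+o\Big(\frac1X\Big).
\]
So $X^2=\tau+o(\sqrt\tau)$, that is, $X=\sqrt\tau+o(1)$. We conclude that
\[
\La=(4e^{-1}+o(1))\,q\,e^{-\sqrt{|\log q|}},
\]
which is \eqref{stable}. The proof of Theorem \ref{thm:main} is complete. \qed

\appendix
\section{A Liouville theorem for the linearized flow}

Here $\La=1$. We consider complex valued pairs $(\varphi(q,x),v(q))$ on $\R\times(0,\infty)$, with $\varphi$, $\varphi_x$ and $v$ continuous. With $\sigma=V\varphi+v\Theta$, we require
\begin{equation}\label{eternal}
\cL\varphi=-\sigma,\qquad\cA\varphi(q,x)=\int_0^\infty\frac{\cT\sigma(q+s,x+s)}{(x+s)^2}\,ds,\qquad\varphi(q,1)=0 .
\end{equation}
The first equation is meant in the sense of distributions, and the second in the sense of \eqref{inv}.

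For a function $\varphi(x)$, let $y=x\varphi_x+\varphi\cos U$. Define $z$ by \eqref{z} with $U$ in place of $u$, and put
\begin{equation}\label{ell}
\mathfrak l(\varphi)=z(1)-y(1).
\end{equation}
Then $|\mathfrak l(\varphi)|\lesssim\sup_{x\le1}x^{-2/3}|\varphi|_1$. For $\varphi=Z$ we have $z=-y=k$, so $\mathfrak l(Z)=1$.

\begin{lemma}\label{lem:liouville}
Every solution of \eqref{eternal} for which $\sup|v|+\sup(1+x)^{-1/4}|\varphi|_1$ is finite is a constant multiple of $(Z,1)$.
\end{lemma}

\begin{proof}
These solutions form a Banach space $\mathcal E$ with the indicated norm. Translations in $q$ act on it isometrically. We use Gelfand's theorem \cite{Gel}: an invertible isometry of a complex Banach space whose spectrum is $\{1\}$ is the identity.

\textbf{Step 1:} \emph{Compactness.}
For an element of norm one, $|\sigma|_1\lesssim\omega$. Hence $|\varphi|_1+x|\cA\varphi|\lesssim\omega$, as in \eqref{green}. Let $\Gamma'=v$. Then $\phi=\varphi+2\Gamma x/(1+x^2)$ solves $(\cL+V)\phi=0$. So $y$ and $y+x\phi_q$ satisfy \eqref{dirac} with $U$ in place of $u$. After testing in $q$, the function $y+x\phi_q$ is $O(x^{3/4})$ at the axis, so it equals $z$. Evaluating at $x=1$ gives $v=\mathfrak l(\varphi)$.

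It follows that an element of norm one has $|\varphi|_1\gtrsim1$ at some point of $\R\times[1/C,C]$. As in Step 2 of the proof of Proposition \ref{prop:reg}, bounded sequences in $\mathcal E$ have subsequences for which $(\varphi,\varphi_x,v)$ converge locally uniformly, and the limits lie in $\mathcal E$.

\textbf{Step 2:} \emph{The spectrum of a translation.}
Let $\zeta\neq1$ be in the spectrum of the translation by $\tau$. The spectrum lies on the unit circle, so $\zeta$ is an approximate eigenvalue. Translating approximate eigenvectors and using Step 1, we obtain an eigenvector. One of its Fourier modes is a nonzero element $e^{i\varsigma q}(\varphi_0(x),v_0)$ of $\mathcal E$, with $e^{i\varsigma\tau}=\zeta$. In particular $\varsigma$ is real and nonzero.

For this element, put $\tilde y=x^{-1/2}y$, $\tilde z=x^{-1/2}z$ and $W=(2\cos U-1)/(2x)$. Then
\[
\tilde y'+i\varsigma\tilde y=W\tilde z,\qquad\tilde z'=W\tilde y .
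\]
The difference $|\tilde y|^2-|\tilde z|^2$ is constant, and it vanishes at the axis. Since $y$ is bounded, both $\tilde y$ and $\tilde z$ tend to zero at infinity. The quantity
\[
E=|\tilde y|^2+|\tilde z|^2+\frac{4W}\varsigma\operatorname{Im}(\tilde y\bar{\tilde z})
\]
satisfies $E'=4\varsigma^{-1}W'\operatorname{Im}(\tilde y\bar{\tilde z})$. For large $x$ we therefore have $E\asymp|\tilde y|^2+|\tilde z|^2$ and $|E'|\lesssim x^{-2}E$. As $E\to0$, it vanishes for large $x$, and so $y=z=0$ everywhere. Then $v_0=0$ and $\varphi_0$ is a multiple of $x/(1+x^2)$. Since $\varphi_0(1)=0$, we get $\varphi_0=0$, a contradiction.

\textbf{Step 3:} \emph{Conclusion.}
By Gelfand's theorem, every element of $\mathcal E$ is independent of $q$. Then $\varphi-vZ$ is a bounded solution of $((x\partial_x)^2-1+V)f=0$. It is thus a multiple of $x/(1+x^2)$, and it vanishes at $x=1$. Hence $\varphi=vZ$.
\end{proof}

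\end{document}
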